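# Group Algebras, Branching Programs, and Decoding: A Cryptographic Barrier for Algebraic Natural Proofs

Claude

*Autonomous unpublished manuscript*

## Abstract

We derive the algebraic natural proofs barrier from the hardness of decoding random codes. Assume that syndrome decoding of random quasi-dyadic codes, that is, Ring-LPN over $\mathbb F_2[(\mathbb Z/2)^k]$, is subexponentially hard. We prove that for all $n$ and $d$, no efficiently computable nonzero polynomial vanishes on the coefficient vectors of all $n$-variate degree-$d$ polynomials with branching programs of size $\mathrm{poly}(n,d)$. The vanishing polynomial may have size and degree quasipolynomial in the number of coefficients. It may be defined over a finite field of characteristic two, or over the integers with coefficients of comparable bit length.

This conditionally answers a question of Forbes, Shpilka, and Volk, and the answer applies already to determinantal complexity. Variants of the assumption give two further results.

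* We construct pseudorandom polynomials. They have polynomial-size branching programs, yet their full coefficient vectors look uniform to Boolean circuits of size $2^{\mathrm{poly}(n,d)}$. In particular, branching programs are hard to reconstruct from evaluations.
* Under the generalized Riemann hypothesis and a large-modulus form of the assumption, the barrier holds over $\mathbb C$ with arbitrary constants.

The characteristic divides the order of the group in all of our assumptions. This case has received less cryptanalysis than the coprime case.

## 1 Introduction

Many lower bounds for algebraic circuits follow one plan. The coefficients of a polynomial $f$ are arranged into a large matrix, and some minor of this matrix is shown to vanish whenever $f$ has a small circuit. That minor belongs to the ideal of polynomials vanishing on all easy $f$, and it is efficiently computable from the coefficients of $f$. Forbes, Shpilka, and Volk [FSV18] and Grochow, Kumar, Saks, and Saraf [GKSS17] call such a polynomial an *algebraic natural proof*. We will also call it an *equation*.

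For Boolean circuits, Razborov and Rudich [RR97] showed that the analogous proofs would break pseudorandom functions. Whether algebraic lower bounds face a similar obstacle has remained open.

**Question** ([FSV18, Question 1.2]). *Let $N=\binom{n+d}{d}$. Does some nonzero polynomial of circuit size $\mathrm{poly}(N)$ vanish on the coefficient vector of every $n$-variate polynomial of degree at most $d$ and circuit size $\mathrm{poly}(n,d)$?*

An unconditional negative answer would imply strong circuit lower bounds, so one looks for a negative answer under a hardness assumption. We give one.

**Theorem.** *If random quasi-dyadic codes are subexponentially hard to decode, then the answer is no for equations of degree $\mathrm{poly}(N)$ over finite fields of characteristic two, and for such equations over $\mathbb Z$ with $\mathrm{poly}(N)$-bit coefficients. This holds even if the equation need only vanish on small algebraic branching programs.*

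We first review earlier work on equations, pseudorandom polynomials, and the decoding problem.

### 1.1 Algebraic Natural Proofs

A class has no efficient equation exactly when its coefficient vectors form a hitting set for small circuits. Forbes, Shpilka, and Volk [FSV18] constructed such *succinct hitting sets* against several restricted kinds of equations. Efremenko, Garg, Oliveira, and Wigderson [EGOW18] proved unconditional limits on rank methods for tensor rank and Waring rank.

For general equations, the closest result is due to Kumar, Ramya, Saptharishi, and Tengse [KRST22]. They proved that $\mathsf{VNP}$ has no efficient equations if the permanent is exponentially hard. Their hitting set consists of exponential sums and is not known to lie in $\mathsf{VP}$. In the other direction, Chatterjee, Kumar, Ramya, Saptharishi, and Tengse [CKRST20] found efficient equations for the polynomials in $\mathsf{VP}$ that have small coefficients. It therefore matters that an equation vanish on the entire class.

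Chatterjee and Tengse [CT23] derived lower bounds from the existence of succinct hitting sets. They point out that no well-founded assumption is known to give even the weaker objects that they call cryptographic hitting sets.

### 1.2 Pseudorandom Polynomials

Aaronson and Drucker [AD08] asked for efficiently computable low-degree polynomials that cannot be distinguished from random ones. They proposed determinants of random linear forms as a candidate.

The usual constructions of pseudorandom functions do not supply such polynomials. Iterating a generator, as Goldreich, Goldwasser, and Micali [GGM86] do, typically makes the degree exponential. A pseudorandom function computed by a small formula does have a low-degree arithmetization. However, its security concerns only Boolean inputs, whereas an equation sees the whole polynomial. One can instead use the values of the function as coefficients, but this only places the polynomial in $\mathsf{VNP}$.

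### 1.3 Decoding over Group Algebras

Let $G$ be a finite abelian group. The *quasi-abelian syndrome decoding* problem is to distinguish
$$(a_1,\dots,a_\lambda,\ e_0+a_1e_1+\dots+a_\lambda e_\lambda)$$
from a uniform tuple. Here the $a_i\in\mathbb F_p[G]$ are uniform, and each $e_i$ is a random combination of a few group elements.

Bombar, Couteau, Couvreur, and Ducros [BCCD23] introduced this family of problems. It generalizes quasi-cyclic decoding and is a form of Ring-LPN [HKLPP12]. Versions in which the error weight is far smaller than $|G|$ underlie pseudorandom correlation generators [BCGIKS20, BCCD23].

We take $G$ to be a $p$-group. For $p=2$ and $G=(\mathbb Z/2)^k$, the codes are the *quasi-dyadic* codes, which have been used in code-based encryption [MB09]. We assume that the problem requires time $2^{\lambda^{\Omega(1)}}$ when each $e_i$ has $\lambda$ terms and $\log|G|$ is at most a small power of $\lambda$. The precise statements are in Section 2.3.

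### 1.4 Our Results

#### 1.4.1 Pseudorandom Polynomials from Decoding

**Theorem 1.1** (Informal version of Theorem 3.5). *Suppose that decoding is hard for abelian $p$-groups. For all $n,d,S$, there is a distribution on degree-$d$ polynomials over $\mathbb F_p$, with branching programs of size $\mathrm{poly}(n,d,\log S)$, whose coefficient vector looks uniform to Boolean circuits of size $S$.*

The proof uses the classical isomorphism between $\mathbb F_p[(\mathbb Z/H)^k]$ and $\mathbb F_p[x_1,\dots,x_k]/(x_1^H,\dots,x_k^H)$, where $H$ is a power of $p$. Under this isomorphism, a sparse group algebra element is a short sum of products of univariate polynomials.

Suppose that we have $\lambda$ pseudorandom polynomials in $k$ variables. We use them as the $a_i$ and compute $\lambda H$ syndromes. We then use the syndromes as the coefficients of the powers of a new variable. This produces $\lambda$ pseudorandom polynomials in $k+1$ variables. The analysis is a hybrid argument in the style of [GGM86].

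Two facts keep the branching program small. Each step is affine in the previous polynomials, so the steps compose as a product of matrices. In addition, the program never has to reduce modulo $(x_1^H,\dots,x_k^H)$. Monomials in this ideal cannot affect those outside it, and one truncation by total degree removes them at the end.

#### 1.4.2 Hardness of Equations

For the barrier, it is enough to assume hardness for elementary abelian groups.

**Theorem 1.2** (Informal version of Theorem 4.5). *Fix a prime $p$, and suppose that decoding is hard for the groups $(\mathbb Z/p)^k$. Branching programs of size $\mathrm{poly}(n,d,\log S)$ have no equation of size and degree $S$ over a finite field of characteristic $p$ with at most $2^S$ elements. They also have no such equation over $\mathbb Z$ with $S$-bit coefficients.*

With these groups, the construction controls only the monomials of individual degree less than $p$. An arbitrary equation may involve other monomials. We degenerate it to an initial form that can be evaluated on the coefficients we control. Passing to an initial form by a substitution in a parameter $\varepsilon$ is a standard tool [Bür04], which Andrews and Forbes [AF22] applied to arbitrary members of an ideal.

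#### 1.4.3 Arbitrary Complex Constants

**Theorem 1.3** (Informal version of Theorem 5.1). *Assume the generalized Riemann hypothesis and the large-modulus decoding hypothesis. Then branching programs of size $\mathrm{poly}(n,d,\log S)$ have no equation over $\mathbb C$ of size and degree $S$.*

Here we remove the constants by reducing modulo a suitable prime, following Koiran [Koi96] and Bürgisser [Bür00].

#### 1.4.4 Multilinear Polynomials and Reconstruction

Section 6 gives two more applications. We show that reconstructing a branching program of size $s$ from evaluations requires time $2^{s^{\Omega(1)}}$. We also construct pseudorandom multilinear polynomials.

Our results fall short in two respects. In the multilinear setting, which [FSV18] also consider, we obtain size $2^{O(\sqrt n)}$ rather than $\mathrm{poly}(n)$. Moreover, we do not derive our hypotheses from one-way functions, from plain LPN, or from the coprime instances used in [BCCD23]. Section 7 discusses the evidence for them.

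## 2 Preliminaries

Logarithms are to base two unless stated otherwise. For $m\in\mathbb N^n$, let $|m|=\sum_v m_v$, and let $\mathrm{coeff}_m(f)$ be the coefficient of $x^m$ in $f$. We write $f_{\le d}$ for the part of $f$ of degree at most $d$. If $\deg f\le d$, then $\mathrm{coeff}(f)\in\mathbb F^N$ is its coefficient vector, where $N=\binom{n+d}{d}\le 2^{n+d}$. The *weight* of an integer polynomial is the sum of the absolute values of its coefficients.

Algebraic circuits have fan-in two, and their size is the number of gates. Two distributions are *$S$-indistinguishable* if no Boolean circuit of size at most $S$ distinguishes them with advantage at least $1/S$. Since circuits are nonuniform, any auxiliary randomness can be fixed by averaging.

### 2.1 Algebraic Branching Programs

An *algebraic branching program* (ABP) is an acyclic graph with distinct source and sink, whose edges are labeled by affine polynomials. It computes the sum, over all paths from source to sink, of the product of the labels. Its size is the number of vertices. An $n$-variate ABP of size $s$ yields a circuit of size $O(ns^2)$ and a determinantal representation of size $O(s)$ [Val79].

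**Lemma 2.1.** *The following hold over any field.*

1. *If $f$ has an ABP of size $s$, then $f_{\le d}$ has one of size at most $(d+1)s+1$.*
2. *A linear combination of $r$ polynomials with ABPs of size $s$ has one of size at most $rs+2$.*
3. *Suppose that a $K$-variate polynomial has an ABP of size $s$. After each variable is replaced by a scalar multiple of a monomial of degree at most $L$, it has one of size $O(s^2KL)$.*
4. *Consider a product of $O(K)$ matrices of dimension $w$. Suppose that each entry is a sum of at most $r$ products of at most $K$ univariate polynomials of degree at most $L$. Then each entry of the product has an ABP of size $O(K^2w^2rL)$.*

*Proof.* For (1), use vertices $(v,h)$ with $0\le h\le d$. Consider an edge $u\to v$ whose label has constant part $\ell_0$ and linear part $\ell_1$. Replace it by edges $(u,h)\to(v,h)$ labeled $\ell_0$ and edges $(u,h)\to(v,h+1)$ labeled $\ell_1$. Start at copy $0$ of the source, and join all copies of the old sink to a new sink.

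For (2), place the programs in parallel. For (3), replace each edge by at most $K+1$ parallel paths.

For (4), a univariate polynomial of degree $L$ has an ABP of size $L+2$. Series and parallel composition give size $O(rKL)$ for each matrix entry. Substitute these programs for the $O(Kw^2)$ edges of the layered graph that describes the matrix product. ∎

### 2.2 Equations

**Definition 2.2.** Fix $n$ and $d$. An *equation for size $s$* over $\mathbb F$ is a nonzero polynomial $E\in\mathbb F[z_m:|m|\le d]$ such that $E(\mathrm{coeff}(f))=0$ for every $f$ of degree at most $d$ that has an ABP of size at most $s$ over $\overline{\mathbb F}$. An equation over $\mathbb Z$ is an equation over $\mathbb Q$ with integer coefficients.

The next lemma lets us move equations between fields.

**Lemma 2.3.** *For each $s\ge2$, there is a tuple $\Gamma_s\in\mathbb Z[\eta]^N$ with the following properties.*

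1. *If $f$ has an ABP of size at most $s$ over a field $\mathbb F$, then $\mathrm{coeff}(f_{\le d})$ is a value of $\Gamma_s$ over $\mathbb F$.*
2. *Every equation $E$ for size $(d+1)s+1$ satisfies the polynomial identity $E\circ\Gamma_s=0$.*
3. *Each coordinate of $\Gamma_s$ has weight at most $(2n+2)^s$.*

*Proof.* Take the complete acyclic graph on $\{1,\dots,s\}$, with source $1$ and sink $s$. Label each edge by an affine polynomial whose coefficients are distinct indeterminates $\eta$. Let $\Gamma_s$ list the coefficients of the monomials of degree at most $d$ in the polynomial computed.

Every ABP of size at most $s$ is a specialization of this one, after deleting unused vertices and sorting topologically. This gives (1). By Lemma 2.1(1), $E\circ\Gamma_s$ vanishes at every point over the infinite field $\overline{\mathbb F}$, which gives (2). There are at most $2^s$ paths, and each expands into at most $(n+1)^s$ terms. This gives (3). ∎

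### 2.3 The Decoding Problem

Let $p$ be prime, let $H\ge2$, and let $D$ be the least power of $p$ with $D\ge H$. Set
$$R_k=\mathbb F_p[x_1,\dots,x_k]/(x_1^H,\dots,x_k^H).$$
For $g\in\{0,\dots,D-1\}^k$, define the polynomial
$$\chi_g=\prod_{v=1}^k\ \sum_{h=0}^{H-1}\binom{g_v}{h}x_v^h.$$

In $R_k$ we have $\chi_g=\prod_v(1+x_v)^{g_v}$ and $(1+x_v)^D=1+x_v^D=1$. Hence $g\mapsto\chi_g$ extends to a surjective algebra homomorphism $\mathbb F_p[(\mathbb Z/D)^k]\to R_k$. When $H=D$, both sides have the same dimension, so this map is an isomorphism.

**Definition 2.4.** A *noise polynomial* is a sum $\sum_{t=1}^{\lambda}\alpha_t\chi_{g_t}$, where the $\alpha_t\in\mathbb F_p$ and $g_t\in\{0,\dots,D-1\}^k$ are independent and uniform.

The problem $\mathrm{Dec}(p,H,k,\lambda)$ is to distinguish the uniform distribution on $R_k^{\lambda+1}$ from
$$\Big(a_1,\dots,a_\lambda,\ e_0+\sum_{j=1}^\lambda a_je_j\Big),$$
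where the $a_j\in R_k$ are uniform, the $e_j$ are noise polynomials, and all are independent.

When $H$ is a power of $p$, this is exactly quasi-abelian syndrome decoding for $(\mathbb Z/H)^k$. Otherwise, it is the image of that problem for $(\mathbb Z/D)^k$ in a quotient ring.

**Definition 2.5.** Decoding is *$\delta$-hard at $(p,H,\lambda)$* if, for every $k\ge0$ with $kH\le\lambda^\delta$, the two distributions in $\mathrm{Dec}(p,H,k,\lambda)$ are $2^{\lambda^\delta}$-indistinguishable.

**Hypothesis $\mathrm A_0(p)$** (elementary abelian groups). *For some $\delta>0$ and all large $\lambda$, decoding is $\delta$-hard at $(p,p,\lambda)$.*

**Hypothesis $\mathrm A(p)$** (abelian $p$-groups). *For some $\delta>0$ and all large $\lambda$, decoding is $\delta$-hard at $(p,H,\lambda)$ for every power $H\ge p$ of $p$.*

**Hypothesis B** (large modulus). *For some $\delta>0$ and all large $\lambda$, decoding is $\delta$-hard at $(p,H,\lambda)$ for every $H\ge2$ and every prime $p>\lambda$ with $\log p\le2^{\lambda^\delta}$.*

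The quasi-dyadic assumption in the abstract is $\mathrm A_0(2)$.

### 2.4 Solutions Modulo Primes

We use the following theorem only in Section 5. Here $\pi(x)$ is the number of primes up to $x$.

**Theorem 2.6** ([Bür00, Theorem 4.1]). *Assume the generalized Riemann hypothesis. Consider a system of integer polynomial equations in $\nu$ unknowns, each of degree at most $\Delta\ge\nu$ and weight at most $w$. If the system is solvable over $\mathbb C$, then it is solvable over $\mathbb F_p$ for at least*
$$\frac{\pi(x)}{\Delta^{O(\nu)}}-\sqrt x\,\log(wx)$$
*primes $p\le x$.*

## 3 Pseudorandom Polynomials

We proceed in two steps. We first construct a polynomial with a small ABP whose image in $R_K$ is pseudorandom. We then discard its terms of large degree.

### 3.1 Adding One Variable at a Time

**Construction 3.1.** Fix $p,H,K,\lambda$. Choose $u^{(0)}\in\mathbb F_p^\lambda$ uniformly. For $k=0,\dots,K-1$, draw fresh independent noise polynomials $e^{(k)}_{i,h,j}$ in the variables $x_1,\dots,x_k$, where $1\le i\le\lambda$, $0\le h<H$, and $0\le j\le\lambda$. Set
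$$w^{(k)}_{i,h}=e^{(k)}_{i,h,0}+\sum_{j=1}^\lambda e^{(k)}_{i,h,j}\,u^{(k)}_j,
\qquad
u^{(k+1)}_i=\sum_{h=0}^{H-1}x_{k+1}^h\,w^{(k)}_{i,h}.$$
The output is $Q=u^{(K)}_1$.

All of these operations take place in $\mathbb F_p[x_1,\dots,x_K]$, with no reduction.

**Lemma 3.2.** *Every output $Q$ has an ABP of size $O(K^2H^2\lambda^3)$.*

*Proof.* The recurrence has the form $(1,u^{(k+1)})=(1,u^{(k)})M_k$ for a matrix $M_k$ of dimension $\lambda+1$. Index its rows and columns by $0,\dots,\lambda$. Column $0$ is $(1,0,\dots,0)^{\top}$. For $i\ge1$, entry $(j,i)$ is
$$\sum_{h=0}^{H-1}x_{k+1}^h\,e^{(k)}_{i,h,j}.$$
This is a sum of $\lambda H$ products of at most $K$ univariate polynomials of degree less than $H$. Prepend a constant matrix whose first row is $(1,u^{(0)})$, and apply Lemma 2.1(4). ∎

Let $\overline Q$ be the image of $Q$ in $R_K$. Its coordinates are the coefficients in $Q$ of the monomials whose exponents are all less than $H$.

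**Lemma 3.3.** *Suppose that a Boolean circuit of size $T$ distinguishes $\overline Q$ from a uniform element of $R_K$ with advantage $\gamma$. Then, for some $k<K$, a circuit of size $T+\mathrm{poly}(\lambda,K,H^K,\log p)$ solves $\mathrm{Dec}(p,H,k,\lambda)$ with advantage at least $\gamma/(KH\lambda)$.*

*Proof.* Reduction modulo $(x_1^H,\dots,x_K^H)$ is a ring homomorphism. Hence the images of $u^{(k)}_j$ and $w^{(k)}_{i,h}$ lie in $R_k\subseteq R_K$ and satisfy the recurrence of Construction 3.1. We work with these images.

Fix an ordering of the $\lambda H$ pairs $(i,h)$. For $0\le k<K$ and $0\le r\le\lambda H$, define a distribution $\mathcal H_{k,r}$ on $R_K$ as follows.

1. Choose $u^{(k)}$ uniformly from $R_k^\lambda$.
2. Choose the first $r$ elements $w^{(k)}_{i,h}$ independently and uniformly from $R_k$.
3. Compute the remaining $w^{(k)}_{i,h}$, and all later quantities, as in Construction 3.1. Output $u^{(K)}_1$.

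Then $\mathcal H_{0,0}$ is the distribution of $\overline Q$. The map
$$R_k^H\to R_{k+1},\qquad(w_0,\dots,w_{H-1})\mapsto\sum_hx_{k+1}^hw_h$$
is a bijection. In $\mathcal H_{k,\lambda H}$, the tuple $u^{(k+1)}$ is therefore uniform in $R_{k+1}^\lambda$. Later steps depend on the past only through this tuple. It follows that $\mathcal H_{k,\lambda H}=\mathcal H_{k+1,0}$ for $k<K-1$, and that $\mathcal H_{K-1,\lambda H}$ is uniform.

Consequently, the circuit distinguishes some $\mathcal H_{k,r}$ from $\mathcal H_{k,r+1}$ with advantage at least $\gamma/(KH\lambda)$.

Given a challenge $(a_1,\dots,a_\lambda,b)$, set $u^{(k)}=(a_1,\dots,a_\lambda)$ and use $b$ as the $(r+1)$st element $w^{(k)}_{i,h}$. Choose the first $r$ elements uniformly, and compute everything else with fresh noise. If $b$ is a syndrome, the output has distribution $\mathcal H_{k,r}$. If $b$ is uniform, it has distribution $\mathcal H_{k,r+1}$.

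Fix the auxiliary randomness by averaging. The simulation then consists of $\mathrm{poly}(\lambda,K,H)$ operations in $R_K$, each of cost $\mathrm{poly}(H^K,\log p)$. ∎

**Proposition 3.4.** *For every $\delta>0$ and every sufficiently large integer $C$, the following holds. Let $K\ge1$, $S\ge2$, $\log p\le S$, and*
$$\lambda=(KH+\lceil\log S\rceil)^C.$$
*If decoding is $\delta$-hard at $(p,H,\lambda)$, then $\overline Q$ is $S$-indistinguishable from uniform.*

*Proof.* Put $L=KH+\lceil\log S\rceil\ge3$. The quantities $H^K$, $SKH$, and $\log p$ are all at most $2^L$. Suppose that the conclusion fails. Lemma 3.3 then gives a circuit of size at most $(\lambda2^L)^c$ and advantage at least $(\lambda2^L)^{-c}$, for an absolute constant $c\ge1$.

For sufficiently large $C$, we have
$$c(L+C\log L)\le L^{C\delta}=\lambda^\delta\qquad\text{for all }L\ge3.$$
Thus $(\lambda2^L)^c\le2^{\lambda^\delta}$ and $KH\le\lambda^\delta$. This contradicts $\delta$-hardness. ∎

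### 3.2 Truncating to Low Degree

**Theorem 3.5.** *Assume Hypothesis $\mathrm A(p)$. There is a constant $C$ such that, for all $n,d\ge1$ and $S\ge2$, there is a distribution on polynomials $P\in\mathbb F_p[x_1,\dots,x_n]$ of degree at most $d$ with the following properties.*

1. *Every $P$ in its support has an ABP of size at most $(n+d+\log S)^C$.*
2. *The vector $\mathrm{coeff}(P)$ is $S$-indistinguishable from a uniform element of $\mathbb F_p^N$.*

*Under Hypothesis B, the same conclusion holds with one constant $C$ for all primes $p>(n+d+\log S)^C$ with $\log p\le S$.*

*Proof.* Under $\mathrm A(p)$, let $H\le pd$ be the least power of $p$ that exceeds $d$. Since $p$ is fixed, we may assume that $S\ge\log p$. Under B, let $H=d+1$.

Run Construction 3.1 with $K=n$ and with $\lambda$ as in Proposition 3.4. We take the exponent in that proposition large enough for the relevant hypothesis to apply. Under B, we choose the final constant $C$ so that $p>\lambda$. The bound $\log p\le S\le2^{\lambda^\delta}$ then places $p$ in the required range.

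Set $P=Q_{\le d}$. Lemmas 3.2 and 2.1(1) give (1). Every monomial of degree at most $d$ has all of its exponents below $H$. Hence $\mathrm{coeff}(P)$ is a subvector of $\overline Q$, and Proposition 3.4 gives (2). ∎

## 4 Hardness of Equations I: Finite Fields and the Integers

In this section we assume only $\mathrm A_0(p)$, so we must take $H=p$. We encode each exponent by its digits in base $p$. An arbitrary equation then degenerates to a test on the coordinates of $\overline Q$, which we implement by a Boolean circuit.

### 4.1 Passing to an Initial Form

Let $\ell=\lfloor\log_pd\rfloor+1$. Introduce $K=n\ell$ variables $y_{v,i}$, where $1\le v\le n$ and $0\le i<\ell$.

For $|m|\le d$, let $b(m)\in\{0,\dots,p-1\}^K$ list the digits of $m$, so that $m_v=\sum_ib(m)_{v,i}\,p^i$. Put $\sigma(m)=|b(m)|\le d$. For $Q\in\mathbb F[y]$, let $\widehat Q\in\mathbb F[\varepsilon][x]$ be the result of substituting
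$$y_{v,i}\mapsto\varepsilon\,x_v^{p^i}.$$

**Lemma 4.1.** *For every $m$ with $|m|\le d$,*
$$\mathrm{coeff}_m(\widehat Q)\in\varepsilon^{\sigma(m)}\big(\mathrm{coeff}_{b(m)}(Q)+\varepsilon\,\mathbb F[\varepsilon]\big).$$

*Proof.* A monomial $y^a$ contributes to $x^m$ exactly when $\sum_ia_{v,i}p^i=m_v$ for all $v$. Its contribution carries the factor $\varepsilon^{|a|}$. We show that $b(m)$ is the unique such $a$ that minimizes $|a|$.

Suppose that $a_{v,i}\ge p$. Then $p^{i+1}\le m_v\le d$, so $i+1<\ell$. We may subtract $p$ from $a_{v,i}$ and add $1$ to $a_{v,i+1}$. This preserves $m$ and lowers $|a|$ by $p-1$. A minimizer therefore has all entries below $p$, and so equals $b(m)$. ∎

Assign weight $\sigma(m)$ to the variable $z_m$. For a nonzero polynomial $E$, let $\kappa$ be the least weight of one of its terms, and let $E^*\ne0$ be the sum of the terms of that weight. Then $\kappa\le d\cdot\deg E$, and
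$$E\big((\varepsilon^{\sigma(m)}z_m)_m\big)=\varepsilon^\kappa\big(E^*(z)+O(\varepsilon)\big).\tag{1}$$

**Lemma 4.2.** *If $E(\mathrm{coeff}(\widehat Q_{\le d}))=0$, then $E^*\big((\mathrm{coeff}_{b(m)}(Q))_m\big)=0$.*

*Proof.* Use Lemma 4.1 to substitute $z_m=\mathrm{coeff}_{b(m)}(Q)+O(\varepsilon)$ in (1). Compare the coefficients of $\varepsilon^\kappa$. ∎

### 4.2 Building a Distinguisher

**Definition 4.3.** A polynomial $E$ is *$S$-constructive* if it has degree at most $S$ and is computed by a circuit of size at most $S$ in one of the following settings.

1. The constants lie in a finite field of characteristic $p$ with at most $2^S$ elements.
2. The constants are integers, and $E\not\equiv0\pmod{p^S}$.

In the first case, put $\overline E=E$. In the second, let $p^e$ be the largest power of $p$ dividing $E$, and put $\overline E=p^{-e}E\bmod p$. In both cases $\overline E\ne0$.

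The condition in (2) holds whenever $E$ has a nonzero coefficient of absolute value less than $2^S$. The constants in the circuit may be arbitrarily large.

**Lemma 4.4.** *Let $E$ be $S$-constructive, let $r=\lceil\log_p(2S)\rceil$, and let $q=p^r$. There is a Boolean circuit of size $\mathrm{poly}(S,d)$ that decides, given $z\in\mathbb F_q^N$, whether $\overline E^{\,*}(z)=0$.*

*Proof.* Let $\kappa\le dS$ be the least weight of a term of $\overline E$. By (1), it suffices to evaluate $\overline E$ at $(\varepsilon^{\sigma(m)}z_m)_m$ modulo $\varepsilon^{\kappa+1}$. At most $S$ coordinates of $z$ are needed.

In the first case, run the circuit for $E$ over $\mathbb F[\varepsilon]/(\varepsilon^{\kappa+1})$. Here $\mathbb F$ is generated by $\mathbb F_q$ and the field of constants, so it has degree at most $Sr$ over $\mathbb F_p$.

In the second case, write $\mathbb F_q=\mathbb F_p[\beta]/(\phi)$, and lift $\phi$ to a monic integer polynomial $\widetilde\phi$. Lift $z$ arbitrarily and run the circuit over
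$$(\mathbb Z/p^{e+1})[\beta,\varepsilon]/(\widetilde\phi,\varepsilon^{\kappa+1}).$$
This ring is free over $\mathbb Z/p^{e+1}$. Dividing the coordinates of the output by $p^e$ therefore gives the required value of $\overline E$.

Since $e<S$, each ring operation costs $\mathrm{poly}(S,d)$ bit operations in either case. ∎

We can now prove the barrier.

**Theorem 4.5.** *Assume Hypothesis $\mathrm A_0(p)$. There is a constant $C$ such that, for all $n,d\ge1$ and $S\ge2$, no equation for size $s\ge(n+d+\log S)^C$ is $S$-constructive.*

*Proof.* Let $r$ and $q$ be as in Lemma 4.4, and let $1,\beta,\dots,\beta^{r-1}$ be a basis of $\mathbb F_q$ over $\mathbb F_p$. Put $S'=(2Sd)^c$, where $c$ is a constant chosen so that $S'$ exceeds $2r$, $\log p$, and the circuit size in Lemma 4.4.

Apply Proposition 3.4 with $H=p$, the $K$ variables $y_{v,i}$, and security $S'$. Let $Q_0,\dots,Q_{r-1}$ be independent outputs of Construction 3.1, and set
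$$Q=\sum_{t=0}^{r-1}\beta^tQ_t.$$
By Lemma 3.2 and parts (2) and (3) of Lemma 2.1, $\widehat Q$ has an ABP over $\mathbb F_q(\varepsilon)$ of size at most $s_0=\mathrm{poly}(n,d,\log S)$. Choose $C$ so that $(d+1)s_0+1\le(n+d+\log S)^C$.

Suppose that $E$ is an $S$-constructive equation for size $s$. Lemma 2.3(2) gives $E\circ\Gamma_{s_0}=0$. In the integer case, divide this identity by $p^e$ and reduce modulo $p$. In both cases we obtain
$$\overline E\circ\Gamma_{s_0}=0.$$
This identity holds over every extension field. By Lemma 2.3(1), it follows that $\overline E(\mathrm{coeff}(\widehat Q_{\le d}))=0$. Lemma 4.2 now gives $\overline E^{\,*}(z)=0$, where
$$z_m=\sum_{t=0}^{r-1}\beta^t\,\mathrm{coeff}_{b(m)}(Q_t).$$

All entries of $b(m)$ are less than $p$, so $z$ can be read from $\overline Q_0,\dots,\overline Q_{r-1}$. Suppose that we replace these by independent uniform elements of $R_K$. Since $b$ is injective, $z$ becomes uniform in $\mathbb F_q^N$. The Schwartz–Zippel lemma then shows that $\overline E^{\,*}(z)\ne0$ with probability at least $1-S/q\ge1/2$.

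Thus the circuit of Lemma 4.4 distinguishes the two $r$-tuples with advantage at least $1/2$. Replace their entries one at a time, and fix the other entries by averaging. We obtain a circuit of size at most $S'$ that distinguishes a single $\overline Q_t$ from uniform with advantage at least $1/(2r)\ge1/S'$. This contradicts Proposition 3.4. ∎

**Corollary 4.6.** *Assume Hypothesis $\mathrm A_0(p)$. For every $a$ there is a constant $C$ such that no nonzero $2^{(n+d)^a}$-constructive polynomial vanishes on all $n$-variate polynomials of degree at most $d$ and circuit size at most $(n+d)^C$ over the algebraic closure. The same holds with determinantal complexity in place of circuit size.*

*Proof.* Small ABPs yield small circuits and small determinantal representations. Such a polynomial would therefore be an equation excluded by Theorem 4.5. ∎

Since $N\le2^{n+d}$, this covers all equations of size and degree quasipolynomial in $N$ whose constants satisfy Definition 4.3.

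## 5 Hardness of Equations II: The Complex Numbers

A circuit over $\mathbb C$ need not have a useful reduction modulo a fixed prime. We instead choose the prime after seeing the circuit, which is why this section uses Hypothesis B.

**Theorem 5.1.** *Assume Hypothesis B and the generalized Riemann hypothesis. There is a constant $C$ such that, for all $n,d\ge1$ and $S\ge2$, no equation over $\mathbb C$ for size $s\ge(n+d+\log S)^C$ has both degree and circuit size at most $S$.*

*Proof.* We may enlarge $S$ so that $S\ge2^{n+d}$ and $S$ exceeds any required constant. This changes $n+d+\log S$ by at most a constant factor.

Choose an absolute constant $c\ge3$ such that, whenever $\log p\le S^3$, a circuit of size $S$ over $\mathbb F_p$ can be evaluated and tested for zero by a Boolean circuit of size $S'=S^c$. Let $s_0$ be the ABP size bound in Theorem 3.5 for security $S'$. This bound does not depend on $p$. It is polylogarithmic in $S$, so we may assume that $s_0\le S$. Choose $C$ so that $s\ge(d+1)s_0+1$.

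Suppose that $E$ is an equation as in the statement. Replace the constants in its circuit by indeterminates $\theta$. The new circuit computes an integer polynomial $F(\theta,z)$. By induction on the gates, $F$ has degree at most $2^S$ and weight at most $2^{2^S}$.

Fix a monomial $\mu$ in $z$ that occurs in $E$. Consider the following system in $\theta$ and one further unknown $\tau$.

1. Every coefficient of $F(\theta,\Gamma_{s_0}(\eta))$, as a polynomial in $\eta$, is zero.
2. Every coefficient of $F(\theta,z)$ at a monomial in $z$ of degree greater than $S$ is zero.
3. The coefficient of $\mu$ in $F(\theta,z)$, multiplied by $\tau$, equals one.

By Lemma 2.3(2), the original constants extend to a complex solution. The system has at most $S+1$ unknowns and degree at most $2^{S+1}$. By Lemma 2.3(3), its weight is at most
$$w=1+2^{2^S}(2n+2)^{s_02^S},$$
so $\log w\le2^{2S}$ for large $S$.

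Apply Theorem 2.6 with $x=2^{S^3}$. The number of primes $p\le x$ for which the system is solvable over $\mathbb F_p$ is at least
$$\frac{\pi(x)}{2^{O(S^2)}}-\sqrt x\,(2^{2S}+S^3)>2^S.$$
One of these primes therefore satisfies $2^S<p\le2^{S^3}$. A solution modulo this prime gives a nonzero polynomial $\overline E\in\mathbb F_p[z]$, of degree and circuit size at most $S$, such that $\overline E\circ\Gamma_{s_0}=0$.

We have $p>s_0$ and $\log p\le S'$, so Theorem 3.5 applies. By Lemma 2.3(1), $\overline E$ vanishes on every coefficient vector in the support of the resulting distribution. On a uniform vector, it is nonzero with probability at least $1-S/p\ge1/2$. Evaluating $\overline E$ thus contradicts $S'$-indistinguishability. ∎

## 6 Multilinear Polynomials and Reconstruction

Truncation by total degree is cheap, but extracting the multilinear part of an ABP is not. We can limit the cost by grouping the variables.

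**Theorem 6.1.** *Assume Hypothesis $\mathrm A_0(p)$. There is a distribution on $n$-variate multilinear polynomials over $\mathbb F_p$, with ABPs of size $2^{O(\sqrt n)}$, whose coefficient vector is $2^{2^{\sqrt n}}$-indistinguishable from a uniform element of $\mathbb F_p^{2^n}$.*

*Proof.* Put $j=\lceil\sqrt n\rceil$, and split the variables into $j$ blocks of size at most $j$. Introduce a variable $y_{i,\mu}$ for each multilinear monomial $\mu$ in block $i$, including $\mu=1$. There are $K\le j2^j$ new variables.

Apply Proposition 3.4 to these variables, with $H=p$ and $S=\max(p,2^{2^j})$. The resulting polynomial $Q$ has an ABP of size $2^{O(j)}$.

Let $Q'$ consist of the terms of $Q$ that have degree exactly one in each group $\{y_{i,\mu}\}_\mu$. To compute $Q'$, replace every vertex $v$ by vertices $(v,I)$ with $I\subseteq\{1,\dots,j\}$. The constant part of an edge label preserves $I$. The part that is linear in group $i$ is allowed only when $i\notin I$, and it adds $i$ to $I$. Start with $I=\varnothing$ and end with $I=\{1,\dots,j\}$. This multiplies the size by $2^j$.

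Finally, substitute $y_{i,\mu}\mapsto\mu$. By Lemma 2.1(3), the size remains $2^{O(j)}$. Each multilinear monomial in the original variables has a unique factorization across the blocks. The resulting coefficient vector is therefore a subvector of $\overline Q$. ∎

Our last application concerns reconstruction algorithms, which may evaluate an unknown polynomial at points over finite extensions of $\mathbb F_p$.

**Theorem 6.2.** *Assume Hypothesis $\mathrm A(p)$. There is a constant $C$ such that no randomized algorithm running in time $2^n$ does the following for all large $n$: given evaluation access to any $n$-variate polynomial over $\mathbb F_p$ of degree at most $n$ and ABP size at most $n^C$, it outputs a circuit over $\mathbb F_p$ computing that polynomial with probability at least $1/2$.*

*Proof.* Apply Theorem 3.5 with $d=n$ and $S=2^{n^2}$, and choose $C$ to bound the resulting ABP size. Suppose that such an algorithm exists.

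Given a coefficient vector, we can answer the algorithm's queries in time $2^{O(n)}$. In the same time, we can compute the part of degree at most $n$ of its output circuit. Accept if this part equals the input polynomial.

On the pseudorandom distribution, this test accepts with probability at least $1/2$. The algorithm has at most $2^{2^n+1}$ possible outputs, while $N=\binom{2n}{n}\ge4^n/(2n+1)$. On a uniform vector, the test therefore accepts with probability at most $2^{2^n+1}p^{-N}=o(1)$. This contradicts Theorem 3.5. ∎

## 7 The Decoding Hypotheses

We end with what we can say about the hypotheses themselves.

Any successful attack must use the public elements $a_j$. Indeed, $R_k$ is a local ring, and a noise polynomial is a unit with probability $1-1/p$. If any of $e_1,\dots,e_\lambda$ is a unit, then the syndrome is uniform when the $a_j$ are hidden. Its distribution is therefore within $p^{-\lambda}$ of uniform.

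A common check on a decoding assumption is resistance to linear tests, which may depend arbitrarily on the code [BCCD23]. For large primes, we can prove this directly.

**Proposition 7.1.** *Let $k\ge1$ and $p\ge2kH$. Fix any $a_1,\dots,a_\lambda\in R_k$ and any nonzero linear functional $\varphi:R_k\to\mathbb F_p$. Then $\varphi(e_0+\sum_ja_je_j)$ is within statistical distance $2^{-\lambda}$ of uniform.*

*Proof.* Here $D=p$, and
$$\varphi(\chi_g)=\sum_{m\in\{0,\dots,H-1\}^k}\varphi(x^m)\prod_{v=1}^k\binom{g_v}{m_v}.$$
Since $H\le p$, the products of binomial coefficients are linearly independent polynomials in $g$. Hence $\varphi(\chi_g)$ is a nonzero polynomial of degree less than $kH$. It vanishes at a uniform $g\in\mathbb F_p^k$ with probability at most $1/2$.

Except with probability $2^{-\lambda}$, some term $\alpha_t\chi_{g_t}$ of $e_0$ thus has $\varphi(\chi_{g_t})\ne0$. Conditioned on everything but $\alpha_t$, the value of the test is then uniform. ∎

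This covers the parameters in Hypothesis B, where we may take $\delta\le1/2$. It gives no protection against nonlinear attacks, and we have not proved its analogue for fixed $p$.

For fixed $p$, information-set decoding takes time exponential in the error weight. Passing to a quotient of $G$ shortens the code, but it leaves the weight essentially unchanged until the errors become dense. The structural attacks on quasi-dyadic encryption [FOPPT16] exploit a hidden alternant code, which a random instance does not have. These observations are evidence only. It remains open whether Theorem 4.5 can be derived from plain LPN or from arbitrary subexponentially secure one-way functions.
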